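\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eqdef}{\triangleq}
\DeclareMathOperator{\Berl}{Berl}
\DeclareMathOperator{\Tr}{Tr}

\title[Twin primes in characteristic two]{The Twin Prime Asymptotic for
Polynomials over Every Finite Field of Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study pairs of irreducible polynomials with a prescribed difference over a
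fixed finite field of characteristic two. Over $\F_2$, infinitely many
irreducible polynomials $P$ have $P+T^2+T$ irreducible. For every power $q$
of two, we prove the Hardy--Littlewood asymptotic for the number of monic
irreducible pairs $(f,f+h)$ of degree $n$. The error is $O(q^n/n^4)$,
uniformly in nonzero $h$ of degree less than $n$. Earlier asymptotics for a
fixed field required the field to be large. The main input is a bilinear
estimate for the M\"obius function. It comes from covering an arithmetic
progression by lines along which a derivative is constant and has only small
prime factors. On each line, an odd pole of Berlekamp's discriminant forces
cancellation.
\end{abstract}

\maketitle

\section{Introduction}

The twin prime problem over a finite field asks how often two polynomials with
a prescribed difference are both irreducible. Write $\M_n$ for the set of monic
polynomials of degree $n$ in $\F_q[T]$, call a monic irreducible polynomial a
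\emph{prime}, and put $|f|=q^{\deg f}$. For $h\ne0$ with $\deg h<n$, let
\[
 \pi_2(n;h)\eqdef\#\{f\in\M_n:\ f\text{ and }f+h\text{ are prime}\}.
\]
The Hardy--Littlewood conjecture predicts that
$\pi_2(n;h)\sim\mathfrak S(h)q^n/n^2$, where
\[
 \mathfrak S(h)\eqdef\prod_P\Bigl(1-\frac{\nu_P}{|P|}\Bigr)
 \Bigl(1-\frac1{|P|}\Bigr)^{-2},
 \qquad
 \nu_P\eqdef\begin{cases}1,&P\mid h,\\2,&P\nmid h.\end{cases}
\]
This constant vanishes when $q=2$ and $T^2+T\nmid h$. In every other case it
is bounded below by a positive absolute constant.

The smallest instance of our result concerns the binary field:
\[
 \pi_2(n;T^2+T)\sim\mathfrak S(T^2+T)\,\frac{2^n}{n^2}\qquad(q=2).
\]
These are the binary twin irreducibles considered by Effinger, Hicks, and
Mullen~\cite{EHM}. To our knowledge, even their infinitude was open.

For $q>2$ and constant $h$, infinitude follows from substitution arguments of
Hall~\cite{Hall} and Pollack~\cite{Pollack}. Castillo et al.~\cite{CHLPT}
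proved bounded gaps over every finite field, and infinitude for monomial $h$
when $q>105$. These results give no asymptotic formula. In the limit
$q\to\infty$ with $n$ fixed, the formula is due to Bary-Soroker~\cite{BS} in
odd characteristic and to Carmon~\cite{Carmon} in characteristic two.

For a fixed field, Sawin and Shusterman~\cite[Theorem~1.1]{SS} proved the
conjecture, with a power saving, when $q$ is a power of an odd prime $p$ and
$q>685090p^2$. They asked about characteristic two in
\cite[Remark~1.10]{SS}. The size condition comes from cohomological bounds for
short sums, which become trivial over small fields; see also~\cite{SS25}.
A different approach to Landau's problems, through ratios of $L$-functions and
Betti number bounds, is developed by Gou, Wang, and Xu~\cite{GWX}. The
following theorem has no condition on the size of the field.

\begin{theorem}[Twin primes in characteristic two]
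\label{thm:main}
Let $q$ be a power of two. For every $n\geq1$ and every nonzero
$h\in\F_q[T]$ with $\deg h<n$,
\[
 \pi_2(n;h)=\mathfrak S(h)\frac{q^n}{n^2}+O\Bigl(\frac{q^n}{n^4}\Bigr).
\]
The implied constant depends only on $q$.
\end{theorem}

The uniformity in $h$ also gives a Goldbach statement.

\begin{corollary}
\label{cor:goldbach}
Let $q$ be a power of two and let $h\ne0$. If $q=2$, assume that
$T^2+T\mid h$. Then $P+h$ is prime for infinitely many primes $P$. If
$\deg h$ is large enough in terms of $q$, then $h$ is a sum of two primes of
degree $\deg h+1$.
\end{corollary}

To state the main input, let $\|W\|_A$ denote the least value of
$\sum_\chi|w_\chi|$ over all expansions of a function $W\colon\M_n\to\mathbb C$
as a finite sum $\sum_\chi w_\chi\chi$ of additive characters of $\F_q[T]$.
The indicator of a residue class has norm at most one, and
$\|W\|_\infty\leq\|W\|_A$.

\begin{theorem}[Common-core bilinear bound]
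\label{thm:bilinear}
There are absolute constants $C,\delta>0$ with the following property. Let
$q,n,h$ be as in Theorem~\ref{thm:main}, and let $s,t$ be integers with
\[
 0\leq t\leq s\leq n/2,\qquad t\leq0.495\,n.
\]
Let $\alpha_a,\beta_b,\gamma_d$ have modulus at most one, where $a\in\M_s$,
$b\in\M_{n-s}$, and $d\in\M_t$. Suppose that $\alpha_a=0$ unless $a$ is
squarefree and coprime to $h$, and that $\gamma_d=0$ unless $d$ is coprime
to $h$. Then, for every $W\colon\M_n\to\mathbb C$,
\[
 \sum_{\substack{a,b,d\\ d\mid ab+h}}\alpha_a\beta_b\gamma_d\,W(ab)\,
 \mu\Bigl(\frac{ab+h}{d}\Bigr)
 \ll_q q^n\Bigl(n^C\|W\|_\infty\,q^{-(s-t)/2}+\|W\|_A\,q^{-\delta n}\Bigr).
\]
\end{theorem}

The proof adapts a mechanism that Belinsky and Zabokritskiy~\cite{BZ} used for
generalized covering radii of BCH codes. They complete several targets over
one common core, attach a Berlekamp sign class to each target, and separate
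the classes by odd poles at private divisors. Here the core is a derivative,
shared by all polynomials on a line. The targets are the two values of
$(ab+h)/d$ produced by the Cauchy--Schwarz inequality, and a private simple
pole separates their signs.

Several other ingredients have earlier sources. Carmon~\cite{Carmon} used the
poles of Berlekamp's discriminant to study $\mu$ for large even $q$. The
behavior of $\mu$ on polynomials with a fixed derivative was analyzed by
Conrad, Conrad, and Gross~\cite{CCG}. Sawin and Shusterman~\cite{SS}
introduced its use for twin primes, and we follow their divisor decomposition.
Short sums to smooth moduli are handled by the differencing method of
Heath-Brown~\cite{HB} and Graham--Ringrose~\cite{GR}. Discarding a thin range
of divisors after a preliminary sieve is an idea from the asymptotic
sieve~\cite{Bombieri,FI}.

The difficulty over a small field is that differencing works only on the
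sparse family of lines whose core is smooth. We show that these lines cover
almost every progression with nearly constant multiplicity. This is done for
one target at a time, before the Cauchy--Schwarz inequality. As a result, we
never have to count simultaneous smooth values of two polynomials.

\paragraph{Our contributions.}
\begin{itemize}
\item We prove the twin prime asymptotic over every finite field of
characteristic two, including $\F_2$, uniformly in the difference.
\item We prove a bilinear estimate for $\mu((ab+h)/d)$ with arbitrary
coefficients and with moduli $d$ of degree up to $0.495\,n$.
\item We construct a nearly flat covering of arithmetic progressions by lines
with smooth core.
\end{itemize}

Section~\ref{sec:prelim} fixes notation, states the cited estimates, and proves
the sieve bounds. Section~\ref{sec:twin} deduces Theorem~\ref{thm:main} from
Theorem~\ref{thm:bilinear}. Section~\ref{sec:engine} proves cancellation on a
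line, Section~\ref{sec:cover} constructs the covering, and
Section~\ref{sec:return} combines the two. The local computation with
Berlekamp's discriminant is in Appendix~\ref{app:sign}.

\section{Preliminaries and sieve bounds}
\label{sec:prelim}

From now on $q$ is a fixed power of two, $n$ is large in terms of $q$, and $h$
is nonzero with $\deg h<n$. Implied constants and $o(n)$ terms may depend on
$q$, but not on $h$. We write $O(n^{-\infty})$ for a quantity that is
$O(n^{-c})$ for every fixed $c$. The symbol $\E$ denotes a uniform average,
and $V_j$ is the space of polynomials of degree less than $j$.

Let $\tau$ count monic divisors, let $\varphi$ be Euler's function, and let
$\Lambda$ be the von Mangoldt function. We use the prime polynomial theorem,
Mertens' estimate, and the standard bounds
\[
 \tau(f)\leq q^{o(n)},\quad \frac{|f|}{\varphi(f)}\ll\log n
 \quad(0\leq\deg f\leq2n),
 \qquad
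 \sum_{f\in\M_n}\tau(f)^4\ll n^{15}q^n.
\]

\subsection{Cores and sign classes}

Every polynomial can be written uniquely as $X=X_0^2+TX_1^2$. We call
$\partial X\eqdef X_1$ the \emph{core} of $X$. The map $\partial$ is additive,
its kernel consists of the squares, and
\[
 X'=(\partial X)^2,\qquad \partial(U^2X)=U\,\partial X.
\]
It sends $\M_{2K+1}$ into $\M_K$. A prime divides both $X$ and $\partial X$
exactly when its square divides $X$.

Define the Hasse derivatives by $X(T+x)=\sum_jX^{[j]}(T)x^j$. Then
\begin{equation}
\label{eq:hasse}
 (U^2)^{[2]}=(U')^2,\qquad X^{[3]}=\bigl((\partial X)'\bigr)^2.
\end{equation}

On any finite field of characteristic two, put $\psi(x)=(-1)^{\Tr x}$, where
$\Tr$ is the absolute trace. Put also $\wp(x)=x^2+x$. For a squarefree monic
$Y\in\F_q[T]$ with roots $\theta_i$, Berlekamp's theorem
(\cite{Berlekamp}; see \cite[Section~2.3]{Carmon}) states that
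\begin{equation}
\label{eq:berlekamp}
 \mu(Y)=(-1)^{\deg Y}\psi(\Berl Y),
 \qquad
 \Berl Y\eqdef\sum_{i<j}\frac{\theta_i\theta_j}{(\theta_i+\theta_j)^2}.
\end{equation}

\subsection{Three character-sum estimates}

The first estimate is Weil's bound for Artin--Schreier curves; see
\cite[Section~3]{Carmon} for a statement in characteristic two. Let $\phi$ be a
rational function of degree at most $\Delta$ over a finite field $\F$ of
characteristic two. If $\phi$ has a simple pole, then
\begin{equation}
\label{eq:weil}
 \sum_{x\in\F,\ \phi(x)\ne\infty}\psi(\phi(x))\ll_\Delta|\F|^{1/2}.
\end{equation}

For the second, fix a monic $Q$ and an integer $\lambda\geq0$. Identify two
monic polynomials coprime to $Q$ when they agree modulo $Q$ and have the same
first $\lambda$ coefficients after the leading one. The classes form a group
$G(Q,\lambda)$ of order $\varphi(Q)q^\lambda$~\cite{Hayes}. Its characters are
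extended by zero to polynomials not coprime to $Q$. For a nonprincipal
character $\chi$, the Riemann hypothesis for curves gives~\cite{Rhin}
\begin{equation}
\label{eq:rh}
 \sum_{P\in\M_j\text{ prime}}\chi(P)\ll(\deg Q+\lambda+1)\,q^{j/2}.
\end{equation}

The third is \cite[Theorem~1.8]{SS}, a variant of a theorem of Fouvry and
Michel~\cite{FM}. Unlike the main theorems of~\cite{SS}, it is stated there for
every prime power $q$. For squarefree $Q$, every additive character $\chi$
modulo $Q$, and every $\epsilon>0$,
\begin{equation}
\label{eq:fm}
 \sum_{A\in\M_j,\ (A,Q)=1}\mu(A)\chi(\overline A)
 \ll_{q,\epsilon}|Q|^{3/16+\epsilon}q^{25j/32},
\end{equation}
where $\overline A$ is the inverse of $A$ modulo $Q$.

\subsection{Rough pairs}

Put
\[
 z\eqdef\lfloor n^{9/10}\rfloor,\qquad \ell\eqdef\lceil\log^2n\rceil,
 \qquad
 \Theta\eqdef\prod_{\deg P\leq z}\Bigl(1-\frac{\nu_P}{|P|}\Bigr).
\]
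Mertens' estimate gives $\Theta\ll z^{-2}\log n$. A polynomial is \emph{rough}
if it has no prime factor of degree at most $z$. Let $\mathcal R$ be the set
of $f\in\M_n$ for which $f(f+h)$ is rough. We approximate its indicator by
Brun's weight
\[
 W_0(f)\eqdef\sum_{E\mid f(f+h)}\mu(E),
\]
where $E$ runs over products of at most $\ell$ distinct primes of degree at
most $z$.

\begin{lemma}
\label{lem:sieve}
\begin{enumerate}
\item The function $W_0$ is a signed sum of $q^{o(n)}$ indicators of residue
classes with squarefree moduli of degree $o(n)$. Moreover,
$\|W_0\|_A\leq q^{o(n)}$ and $\|W_0\|_\infty\leq\exp(O(\log^3n))$.
\item Let $\mathcal A\subseteq\M_n$ be a residue class modulo a rough
polynomial of degree at most $0.99\,n$. Then
\[
 \E_{\mathcal A}\,|W_0-\one_{\mathcal R}|^2=O(n^{-\infty}),
 \qquad
 \E_{\mathcal A}\,\one_{\mathcal R}=\Theta+O(n^{-\infty}).
\]
\item For $j\geq1$, at most $q^j/z$ elements of $\M_j$ are rough.
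\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega=\omega(f)\leq2n$ count the primes of degree at most $z$ that divide
$f(f+h)$. The Bonferroni inequalities give
\[
 |W_0-\one_{\mathcal R}|\leq\binom{\omega}{\ell+1}\leq2^{-\ell-1}3^\omega.
\]
Part~(1) follows from this and from $\ell z=o(n)$.

On $\mathcal A$, any $2\ell+2$ of the events $P\mid f(f+h)$, with
$\deg P\leq z$, are independent and have probabilities $\nu_P/|P|$. The means
of $W_0$ and $\binom{\omega}{\ell+1}^2$ therefore equal their values in the
model where all these events are independent. In that model,
\[
 \E\binom{\omega}{\ell+1}^2
 \leq4^{-\ell}\prod_{\deg P\leq z}\Bigl(1+\frac{16}{|P|}\Bigr)=O(n^{-\infty}),
\]
and the probability that $\omega=0$ is $\Theta$. This proves part~(2).

Let $\Phi(j)$ be the proportion of rough elements of $\M_j$. Then $\Phi(0)=1$
and $\Phi(j)=0$ for $1\leq j\leq z$. For $j>z$, sum the identity
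$\deg B=\sum_{E\mid B}\Lambda(E)$ over rough $B\in\M_j$ to obtain
$j\Phi(j)\leq\sum_{z<i\leq j}\Phi(j-i)$. By induction, the right side is at
most $1+(j-z)/z=j/z$.
\end{proof}

Let $\mathcal E$ be the set of $f\in\mathcal R$ that are not squarefree or not
coprime to $h$. The offending prime has degree greater than $z$, so
$|\mathcal E|\ll nq^{n-z}$. The Cauchy--Schwarz inequality and the
fourth-moment bound for $\tau$ now give
\begin{equation}
\label{eq:replace}
 \sum_{f\in\M_n}\bigl(|W_0(f)-\one_{\mathcal R}(f)|+\one_{\mathcal E}(f)\bigr)
 \tau(f)\tau(f+h)=O(q^nn^{-\infty}).
\end{equation}

\section{The twin prime asymptotic}
\label{sec:twin}

This section proves Theorem~\ref{thm:main}. Its one deferred input is
Theorem~\ref{thm:bilinear}, which is proved in Section~\ref{sec:return}.

\subsection{The divisor decomposition}

For $0\leq i,j\leq n$, put
\[
 \mu_i(f)\eqdef\sum_{A\in\M_i,\ A\mid f}\mu(A),
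 \qquad
 C(i,j)\eqdef\sum_{f\in\mathcal R}\mu_i(f)\mu_j(f+h).
\]
The involution $f\mapsto f+h$ shows that $C(i,j)=C(j,i)$. For $f\in\M_n$, we
have $\sum_i\mu_i(f)=0$ and $\sum_ii\,\mu_i(f)=-\Lambda(f)$. Expanding
$(i-j)^2$ therefore gives
\begin{equation}
\label{eq:decomposition}
 \sum_{f\in\mathcal R}\Lambda(f)\Lambda(f+h)
 =-\frac12\sum_{i,j}(i-j)^2\,C(i,j).
\end{equation}
The left side is $n^2\pi_2(n;h)+O(n^2q^{n/2})$. The weight $(i-j)^2$ is small
near the diagonal, which is where Theorem~\ref{thm:bilinear} saves nothing.
Throughout the section we write
\[
 f=A_1B_1,\qquad f+h=A_2B_2,\qquad \deg A_1=i,\quad\deg A_2=j.
\]

\subsection{Short divisors and the main term}

\begin{lemma}
\label{lem:main-term}
The terms with $i,j\leq n/4$ contribute
$q^n(\mathfrak S(h)+O(n^{-\infty}))$ to~\eqref{eq:decomposition}.
\end{lemma}

\begin{proof}
Let $m_i$ be the sum of $\mu(A)/|A|$ over rough $A\in\M_i$. A pair $A_1,A_2$
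with a common factor occurs only for $f\in\mathcal E$, so
\eqref{eq:replace} disposes of such pairs. For coprime rough pairs we apply
Lemma~\ref{lem:sieve}(2). Removing the coprimality condition from the
resulting main term costs at most $q^n\sum_{\deg P>z}|P|^{-2}$. Hence
\[
 C(i,j)=q^n\bigl(\Theta\,m_im_j+O(n^{-\infty})\bigr).
\]
The generating function of the $m_i$ is
\[
 \sum_im_iu^i=(1-u)\mathcal Z(u),
 \qquad
 \mathcal Z(u)\eqdef\prod_{\deg P\leq z}\bigl(1-(u/q)^{\deg P}\bigr)^{-1}.
\]
It is holomorphic for $|u|<q$ and is $O(z^3)$ on the circle $|u|=\exp(1/z)$.
Thus $m_i\ll z^3\exp(-i/z)$, and the sums over $i$ and $j$ may be extended to
infinity. Since $\sum_im_i=0$ and $\sum_ii\,m_i=-\mathcal Z(1)$,
\[
 -\frac{\Theta}2\sum_{i,j\geq0}(i-j)^2m_im_j=\Theta\,\mathcal Z(1)^2.
\]
This is the product defining $\mathfrak S(h)$, restricted to $\deg P\leq z$.
The omitted factors contribute $1+O(nq^{-z})$.
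\end{proof}

\subsection{Divisors of intermediate size}

\begin{lemma}
\label{lem:middle}
If $i\leq j$, $j>n/4$, and $i+j\leq1.01\,n$, then $C(i,j)=O(q^nn^{-\infty})$.
\end{lemma}

\begin{proof}
By \eqref{eq:replace} and Lemma~\ref{lem:sieve}(1), we may replace
$\one_{\mathcal R}$ by $W_0$ and then treat a single residue class modulo a
squarefree $E$ of degree $o(n)$. Fix a squarefree $A_1\in\M_i$, and put
$Q=\operatorname{lcm}(E,A_1)$. If the class is compatible with $A_1\mid f$, the
two conditions say that $f+h\equiv c\pmod Q$ for some $c\equiv h\pmod{A_1}$.
We must estimate
\[
 \Sigma(A_1)\eqdef\sum_{A_2\in\M_j}\mu(A_2)\,
 \#\{B_2\in\M_{n-j}:A_2B_2\equiv c\bmod Q\}.
\]

Split the sum according to $g=(A_2,Q)$. Only $g\mid c$ contributes, and then
$g$ divides $E\cdot(A_1,h)$. Write $A_2=gA$ with $(A,Q)=1$. The congruence
becomes $B_2\equiv(c/g)\overline A\pmod{Q/g}$, and its number of solutions is
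\[
 \frac{q^{n-j}}{|Q/g|}\sum_\chi\chi(T^{n-j})\,\chi\bigl((c/g)\overline A\bigr).
\]
Here $\chi$ runs over the additive characters modulo $Q/g$ that are trivial on
$V_{n-j}$. The prefactor times the number of these characters is
$\max\{1,q^{n-j}/|Q/g|\}$. Estimate~\eqref{eq:fm} therefore gives
\[
 |\Sigma(A_1)|\leq q^{o(n)}\bigl(1+q^{n-i-j}|(A_1,h)|\bigr)q^{3i/16+25j/32}.
\]
We have $\sum_{A_1\in\M_i}|(A_1,h)|\leq\tau(h)q^i$ and $i\leq j$. Hence
\[
 \sum_{A_1}|\Sigma(A_1)|\leq q^{o(n)}\bigl(q^{i+j}+q^n\bigr)q^{-j/32}.
\]
If $i+j\leq n$, this is at most $q^{n-n/128+o(n)}$. Otherwise $j>n/2$, and it
is at most $q^{1.01n-n/64+o(n)}$. Both bounds save a power of $q^n$.
\end{proof}

\subsection{Long divisors}

Put $w\eqdef n^{1/10}$.

\begin{lemma}
\label{lem:long}
If $i+j>1.01\,n$ and $j-i>w$, then $C(i,j)=O(q^nn^{-\infty})$.
\end{lemma}

\begin{proof}
Take $d=B_2$. Let $a$ be whichever of $A_1,B_1$ has the smaller degree, with
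$a=A_1$ in case of a tie, and let $b$ be the other. Then
\[
 s=\min\{i,n-i\}\leq n/2,\qquad t=n-j<0.495\,n,
 \qquad s-t=\min\{i+j-n,\ j-i\}>w.
\]
By~\eqref{eq:replace}, we may first require that $a$ be squarefree and that
$(ad,h)=1$, and then replace $\one_{\mathcal R}$ by $W_0$. The factor
$\mu(A_1)$ is absorbed into $\alpha_a$ or $\beta_b$, while
$\mu(A_2)=\mu((ab+h)/d)$. Theorem~\ref{thm:bilinear} and
Lemma~\ref{lem:sieve}(1) bound the resulting sum by
\[
 q^n\bigl(\exp(O(\log^3n))\,q^{-w/2}+q^{o(n)-\delta n}\bigr).\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:diagonal}
The terms with $i+j>1.01\,n$ and $|i-j|\leq w$ contribute $O(q^n/n^2)$
to~\eqref{eq:decomposition}.
\end{lemma}

\begin{proof}
The terms with $i=j$ have weight zero. Suppose that $i<j$. If $j=n$, then
$1\leq\deg B_1\leq z$, so $B_1$ is not rough and $C(i,j)=0$.

Otherwise $B_1$ and $B_2$ are nonconstant and rough, and
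$\deg(B_1B_2)<0.99\,n$. By Lemma~\ref{lem:sieve}(3), there are at most
$q^{2n-i-j}/z^2$ such pairs. Each coprime pair arises from
$q^{i+j-n}(\Theta+O(n^{-\infty}))$ elements of $\mathcal R$, by
Lemma~\ref{lem:sieve}(2). The other pairs are covered by~\eqref{eq:replace}.
Thus $C(i,j)\ll q^nz^{-4}\log n$. There are $O(nw)$ terms, each of weight at
most $w^2$. Their total is
\[
 \ll q^n\,nw^3z^{-4}\log n\ll q^nn^{-2.3}\log n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:goldbach}]
By the symmetry of $C(i,j)$, Lemmas~\ref{lem:main-term}--\ref{lem:diagonal}
cover every term of~\eqref{eq:decomposition}. They give
$n^2\pi_2(n;h)=\mathfrak S(h)q^n+O(q^n/n^2)$. Under the hypothesis of the
corollary, $\mathfrak S(h)\gg1$. Hence $\pi_2(n;h)>0$ whenever $n>\deg h$ and
$n$ is large in terms of $q$. The last assertion follows by taking
$n=\deg h+1$ and writing $h=f+(f+h)$.
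\end{proof}

\section{Cancellation over a common core}
\label{sec:engine}

We now begin the proof of Theorem~\ref{thm:bilinear}, with $s$ and $t$ fixed
as in its statement. This section defines the lines and shows that two
different targets are uncorrelated along any line on which both cores are
smooth.

\subsection{Lines and smooth cores}

Put
\[
 k\eqdef\lfloor n/10^4\rfloor,\qquad m\eqdef10k,\qquad\rho\eqdef\lfloor k/5\rfloor,
\]
\[
 N\eqdef n-s-t,\qquad e\eqdef N-2m+1,\qquad K\eqdef s+N-m.
\]
The hypotheses on $s$ and $t$ give $N\geq50k$, and so $e>30k$.

Call $a\in\M_s$ \emph{admissible} if it is squarefree and coprime to $h$. For
admissible $a$ and for $d\in\M_t$, put
\[
 \mathcal B(a,d)\eqdef\{b\in\M_{n-s}:d\mid ab+h\}.
\]
This set is empty unless $(a,d)=1$, in which case it is a coset of $dV_N$. The
\emph{target} of $b\in\mathcal B(a,d)$ is $F_a(b)\eqdef(ab+h)/d$. It lies in
$\M_{n-t}$ and is coprime to $a$.

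A \emph{direction} is a prime $M$ of degree $e$. The polynomial $aMF_a(b)$ is
monic of degree $2K+1$, so its core
\[
 L_{a,M}(b)\eqdef\partial\bigl(aMF_a(b)\bigr)
\]
lies in $\M_K$. We suppress $d$ from this notation. Differentiating and
reducing modulo $a$ gives the first of the identities
\begin{equation}
\label{eq:core}
 L_{a,M}(b)^2\equiv a'hM\overline d\pmod a,
 \qquad
 L_{a,M}(b+dg)=L_{a,M}(b)+a\,\partial(Mg)\quad(g\in V_N).
\end{equation}
The second follows from $F_a(b+dg)=F_a(b)+ag$. In particular, the core is
constant on each coset of $dH_M$, where
\[
 H_M\eqdef\{Mx^2:x\in V_m\}\subseteq V_N.
\]
We call these cosets \emph{$M$-lines}. The subgroup $dH_M$ does not depend on
$a$, so different targets can be compared along the same line.

Put $r=\lfloor(K-k)/(2k)\rfloor$. Then $19\leq r\leq10^4$. Since $r$ is bounded
and $k$ is large, we can choose distinct integers $k_1,\ldots,k_r$ in $(k,3k]$
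with sum $K-k$. The set of \emph{smooth cores} is
\[
 \mathcal S\eqdef\{DP_1\cdots P_r:\ D\in\M_k,\ P_j\text{ prime},\
 \deg P_j=k_j,\ P_j\nmid h\}\subseteq\M_K.
\]
The displayed factorization is unique. The unrestricted factor $D$ will make
$\mathcal S$ equidistributed modulo small polynomials. The normalized indicator
\[
 S\eqdef\frac{q^K}{|\mathcal S|}\,\one_{\mathcal S}
\]
has mean one on $\M_K$ and satisfies $\|S\|_\infty\leq n^r$.

\subsection{The sign formula and differencing}

Let $P$ be a prime that divides $\partial Y$ exactly once, and let $\alpha$ be
a root of $P$. By~\eqref{eq:hasse}, $Y^{[3]}(\alpha)\ne0$. Using the character
$\psi$ of $\F_q(\alpha)$, define
\[
 \kappa_P(Y)\eqdef
 \psi\Bigl(\frac{Y^{[2]}(\alpha)^3}{Y^{[3]}(\alpha)^2\,Y(\alpha)}\Bigr)
 \quad\text{if }Y(\alpha)\ne0,
\]
and put $\kappa_P(Y)=0$ otherwise. For a real function $\phi$ on an additive
group, write $\Delta_v\phi(y)\eqdef\phi(y)\phi(y+v)$.

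\begin{proposition}[Sign formula]
\label{prop:sign}
Let $X\in\M_{2K+1}$ have core $D\Pi$, where $D$ and $\Pi$ are monic and
coprime, and $\Pi$ is squarefree and nonconstant. There is a function
$\varepsilon$ on $V_{\deg\Pi+1}$ such that
\[
 \mu(X+D^2G^2)=\varepsilon(G)\prod_{P\mid\Pi}\kappa_P(X+D^2G^2)
 \qquad(\deg G\leq\deg\Pi).
\]
Either $\varepsilon$ is identically zero, or it takes values $\pm1$ and
$\Delta_{v_1}\cdots\Delta_{v_5}\varepsilon=1$ for all $v_1,\ldots,v_5$.
\end{proposition}

The proof is the local calculation in Appendix~\ref{app:sign}. The next lemma
is the standard differencing inequality.

\begin{lemma}
\label{lem:differencing}
Let $H_1,\ldots,H_J$ be subgroups of a finite abelian group. Let
$\phi,\phi_1,\ldots,\phi_J$ be functions on the group with values in $[-1,1]$,
and suppose that $\phi_j$ is invariant under $H_j$. Then
\[
 \Bigl|\E_y\,\phi(y)\prod_{j=1}^J\phi_j(y)\Bigr|^{2^J}
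 \leq\E_{v_1\in H_1}\cdots\E_{v_J\in H_J}
 \bigl|\E_y\,\Delta_{v_1}\cdots\Delta_{v_J}\phi(y)\bigr|.
\]
\end{lemma}

\begin{proof}
Average over the cosets of $H_1$ and apply the Cauchy--Schwarz inequality. This
removes $\phi_1$ and bounds the square of the original average by
\[
 \E_{v_1\in H_1}\E_y\,\Delta_{v_1}\phi(y)\prod_{j\geq2}\Delta_{v_1}\phi_j(y).
\]
Each $\Delta_{v_1}\phi_j$ is still invariant under $H_j$. H\"older's inequality
and induction complete the proof.
\end{proof}

\subsection{Two targets and a private pole}

\begin{proposition}
\label{prop:line}
There is an absolute constant $\delta_1>0$ with the following property. Let
$a\ne\tilde a$ be admissible, let $(d,h)=1$, and let
$b\in\mathcal B(a,d)\cap\mathcal B(\tilde a,d)$. Suppose that $L_{a,M}(b)$ and
$L_{\tilde a,M}(b)$ both lie in $\mathcal S$. Then, for every additive
character $\chi$ of $V_m$,
\[
 \E_{x\in V_m}\,\chi(x)\,\mu\bigl(F_a(b+dMx^2)\bigr)\,
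 \mu\bigl(F_{\tilde a}(b+dMx^2)\bigr)\ll q^{-\delta_1n}.
\]
\end{proposition}

\begin{proof}
Write the two cores as $D\Pi$ and $\tilde D\tilde\Pi$, where
$D,\tilde D\in\M_k$. Neither is divisible by $M$, since $e>3k$. Hence $M$
divides neither $aF_a$ nor $\tilde aF_{\tilde a}$ at any point of the line.
It follows that $\mu(F_a)=\mu(aM)\mu(aMF_a)$ along the line, and likewise for
$\tilde a$. By~\eqref{eq:core}, we also have
$(\Pi,a)=(\tilde\Pi,\tilde a)=1$.

\medskip
\noindent\emph{Factorization into local terms.}
The space $V_m$ is a union of cosets of $D\tilde DV_{8k}$, and it suffices to
treat one coset. After moving $b$ along the line, we may take $x=D\tilde Dy$
with $y\in V_{8k}$. Put
\[
 X=aMF_a(b),\qquad Z=aMD\tilde D,\qquad Y=X+(Zy)^2,
\]
and define $\tilde X,\tilde Z,\tilde Y$ in the same way from $\tilde a$. Up to
sign, the average to be estimated is
$\E_y\,\chi(D\tilde Dy)\mu(Y)\mu(\tilde Y)$. Since
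\[
 \deg(Zy/D)\leq s+e+9k-1=K-k=\deg\Pi,
\]
Proposition~\ref{prop:sign} applies to $Y$, and similarly to $\tilde Y$. If
either function $\varepsilon$ vanishes, there is nothing to prove. Otherwise
the summand has the form
\[
 \eta(y)\prod_{Q\mid\Pi\tilde\Pi}\phi_Q(y).
\]
Here $Q$ runs over distinct primes, and $\phi_Q$ is the product of whichever
of $\kappa_Q(Y)$ and $\kappa_Q(\tilde Y)$ occur. The function $\eta$ takes
values $\pm1$, and all its fivefold differences equal one. By~\eqref{eq:hasse},
$\phi_Q(y)$ depends only on $y$ modulo $Q^2$.

\medskip
\noindent\emph{Choice of the prime.}
The polynomial $b$ is invertible modulo $d$, so $d\mid a+\tilde a$. Moreover,
\begin{equation}
\label{eq:separation}
 \tilde aF_a(b)+aF_{\tilde a}(b)=h\cdot\frac{a+\tilde a}{d}.
\end{equation}
The last quotient is nonzero and has degree less than $s$. The polynomial $\Pi$
is squarefree and coprime to $h$, and its degree exceeds $s$. Hence some prime
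$P\mid\Pi$ does not divide~\eqref{eq:separation}.

Let $Q_1,\ldots,Q_J$ be the other primes dividing $\Pi\tilde\Pi$. Then
$18\leq J\leq2\cdot10^4$. Apply Lemma~\ref{lem:differencing} with
$\phi=\eta\phi_P$ and $H_j=Q_j^2V_k\subseteq V_{8k}$. Since $J\geq5$, the
factor $\eta$ disappears. The $2^J$-th power of the absolute value of our
average is therefore at most
\begin{equation}
\label{eq:cube}
 \E_{v_1\in H_1}\cdots\E_{v_J\in H_J}
 \Bigl|\E_y\prod_{\omega\in\{0,1\}^J}\phi_P(y+v_\omega)\Bigr|,
 \qquad v_\omega\eqdef\sum_j\omega_jv_j.
\end{equation}

\medskip
\noindent\emph{The complete sum.}
Let $\alpha$ be a root of $P$. Since $\deg P^2\leq6k$, the pair
$(\xi,\xi_1)=(y(\alpha)^2,y'(\alpha)^2)$ is uniformly distributed on
$\F_q(\alpha)^2$. The argument of $\psi$ in $\kappa_P(Y)$ is
\begin{equation}
\label{eq:phase}
 \frac{\bigl(X^{[2]}(\alpha)+Z'(\alpha)^2\xi+Z(\alpha)^2\xi_1\bigr)^3}
 {X^{[3]}(\alpha)^2\,\bigl(X(\alpha)+Z(\alpha)^2\xi\bigr)},
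 \qquad Z(\alpha)\ne0.
\end{equation}
Fix $\xi_1$ and regard this as a rational function of $\xi$. Its only possible
finite pole is $\beta=X(\alpha)/Z(\alpha)^2$. For all but one value of
$\xi_1$, the numerator does not vanish there, and $\beta$ is a simple pole.

If $P\mid\tilde\Pi$, then $\kappa_P(\tilde Y)$ contributes a function of the
same shape. Its only possible finite pole is
$\tilde\beta=\tilde X(\alpha)/\tilde Z(\alpha)^2$. We have
$\tilde\beta\ne\beta$, because $P$ does not divide~\eqref{eq:separation}.

Translation by $v_\omega$ moves these points by $v_\omega(\alpha)^2$. Now
$Q_j(\alpha)\ne0$ and $\deg P>k$, so $v_j(\alpha)$ takes $q^k$ distinct values
as $v_j$ runs over $H_j$. Hence, outside a proportion $O(q^{-k})$ of the tuples
$(v_1,\ldots,v_J)$, no translate with $\omega\ne0$ has a pole at $\beta$. For
such tuples and for all but one $\xi_1$, the total phase in~\eqref{eq:cube} is
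a rational function of bounded degree with a simple pole at $\beta$. The
product vanishes at only $O(1)$ values of $\xi$. By~\eqref{eq:weil}, the inner
average is $O(|P|^{-1/2})$.

Thus \eqref{eq:cube} is $O(q^{-k/2})$. Taking the $2^J$-th root proves the
proposition.
\end{proof}

\section{Covering a progression by smooth lines}
\label{sec:cover}

Proposition~\ref{prop:line} applies only when the cores lie in $\mathcal S$.
We show that, for most moduli $d$, these lines cover $\mathcal B(a,d)$ almost
evenly. The normalized covering multiplicity is
\[
 \sigma_{a,d}(b)\eqdef\E_M\,S\bigl(L_{a,M}(b)\bigr),
\]
where $M$ runs over all directions.

\begin{proposition}[Flat covering]
\label{prop:cover}
For every admissible $a$,
\[
 \sum_{d\in\M_t}\ \sum_{b\in\mathcal B(a,d)}|\sigma_{a,d}(b)-1|^2
 \leq q^{t+N-\rho+o(n)}.
\]
\end{proposition}

The proof has three stages. We first show that $\mathcal S$ is equidistributed
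in almost every class modulo $a$. We then show that the classes prescribed by
\eqref{eq:core} are rarely exceptional. Finally, a Fourier argument passes from
these averages to almost every point $b$. Fix an admissible $a$.

\subsection{Typical residue classes}

For a monic $u$ with $\deg u<\rho$, a \emph{$u$-cell} is a coset of
$auV_{N-m-2\rho}$ in $\M_K$. It prescribes a residue class modulo $au$ and the
first
\[
 \lambda=2\rho-\deg u
\]
coefficients after the leading one. Its density in $\M_K$ is $q^{-s-2\rho}$.
An invertible class $c$ modulo $a$ is \emph{typical} if
\[
 |\E_{\mathcal C}\,S-1|\leq q^{-3\rho}
\]
for every such $u$ and every $u$-cell $\mathcal C$ contained in the class $c$.

\begin{lemma}
\label{lem:typical}
At most $q^{s-36k}$ invertible classes modulo $a$ are not typical.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a $u$-cell containing a polynomial $L_0$ coprime to $a$.
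Put $g=(L_0,au)$ and $Q=au/g$. Then $g\mid u$, and $L_0/g$ is coprime to $Q$.
Choose $L=DP_1\cdots P_r$ uniformly from $\mathcal S$. The primes $P_j$ do not
divide $u$. Hence $L\in\mathcal C$ exactly when $g\mid D$ and $L/g$ has the
same class as $L_0/g$ in $G=G(Q,\lambda)$. By orthogonality,
\begin{equation}
\label{eq:orthogonality}
 \Pr(L\in\mathcal C)=\frac1{|g|\,|G|}\sum_\chi\overline\chi(L_0/g)\,
 \Bigl(\E_{D_1\in\M_{k-\deg g}}\chi(D_1)\Bigr)\prod_{j=1}^r\E_{P_j}\chi(P_j).
\end{equation}

For the principal character, inclusion--exclusion shows that the average over
$D_1$ is
\[
 \varphi(Q)/|Q|+O(\tau(Q)q^{\rho-k}).
\]
Each average over $P_j$ is $1+O(n^2q^{-k})$. The principal term is therefore
\[
 q^{-s-2\rho}\bigl(1+O(q^{\rho-k+o(n)})\bigr).
\]
Since $k\geq5\rho$, its relative error is less than $\frac12q^{-3\rho}$.

For a nonprincipal character, \eqref{eq:rh} gives
$\E_{P_j}\chi(P_j)\ll n^2q^{-k_j/2}$. The exclusion of the primes dividing $h$
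does not affect this bound. Let $\mathrm{Err}(\mathcal C)$ be the nonprincipal
part of~\eqref{eq:orthogonality}. For fixed $u$ and $g$, different cells give
different elements of $G$. Parseval's identity on $G$ yields
\[
 \sum_{\mathcal C}|\mathrm{Err}(\mathcal C)|^2\leq q^{k-K+o(n)}.
\]

We have $\E_{\mathcal C}S=q^{s+2\rho}\Pr(L\in\mathcal C)$. A cell that violates
typicality therefore satisfies
$|\mathrm{Err}(\mathcal C)|\geq\frac12q^{-s-5\rho}$. There are at most
$q^{2\rho}$ pairs $(u,g)$, so the number of violating cells is at most
\[
 q^{2s+12\rho+k-K+o(n)}=q^{s-N+11k+12\rho+o(n)}\leq q^{s-36k}.
\]
Every class that is not typical contains one of them.
\end{proof}

\subsection{Averaging over directions and moduli}

Squaring is a bijection modulo the squarefree polynomial $a$. For $(d,a)=1$,
equation~\eqref{eq:core} therefore determines the class of $L_{a,M}(b)$ modulo
$a$. Denote it by $c(M,d)$. It is invertible unless $M\mid a$. Call $M$
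\emph{bad for $d$} if $M\mid a$ or if $c(M,d)$ is not typical, and let $p_d$ be
the proportion of directions that are bad for $d$.

\begin{lemma}
\label{lem:bad}
One has
\[
 \sum_{d\in\M_t,\ (d,a)=1}p_d\leq q^{t-7k}.
\]
\end{lemma}

\begin{proof}
The directions dividing $a$ have proportion $O(n^2q^{-e})$, which is
negligible. For the others, the equality $c(M,d)=c(M_1,d_1)$ is equivalent to
\[
 Md_1\equiv M_1d\pmod a.
\]
Given $M$ and $d_1$, there are at most $\max\{1,q^{e+t-s}\}$ possibilities for
the product $M_1d$, and each has $q^{o(n)}$ factorizations. Since $s\leq n/2$,
\[
 e+t=n-s-2m+1\geq s-2m.
\]
The number of such quadruples is thus at most $q^{2(e+t)-s+2m+o(n)}$. By the
Cauchy--Schwarz inequality and Lemma~\ref{lem:typical}, the number of pairs
$(M,d)$ with $M\nmid a$ whose class is not typical is at most
\[
 \bigl(q^{s-36k}\,q^{2(e+t)-s+20k+o(n)}\bigr)^{1/2}=q^{e+t-8k+o(n)}.
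\]
Divide by the number of directions, which is $q^{e-o(n)}$.
\end{proof}

\subsection{From typical classes to a flat covering}

For a character $\xi$ of the additive group $V_N$, put
\[
 Z_\xi\eqdef\{x\in V_m:\ \xi\text{ is trivial on }x^2V_{e+1}\}.
\]
This is an $\F_q$-subspace of $V_m$. Call $\xi$ \emph{major} if
$\dim Z_\xi>m-\rho$, and \emph{minor} otherwise. The trivial character is major.

\begin{lemma}
\label{lem:arcs}
A minor character is trivial on $H_M$ for a proportion $O(nq^{-\rho})$ of the
directions $M$. A major character is trivial on $u^2V_{N-4\rho}$ for some monic
$u$ with $\deg u<\rho$. In particular, there are at most $q^{5\rho}$ major
characters.
\end{lemma}

\begin{proof}
Evaluate $\E_{M\in V_{e+1}}\E_{x\in V_m}\xi(Mx^2)$ in both orders. This shows
that $\xi$ is trivial on $H_M$ for a proportion exactly $|Z_\xi|/q^m$ of all
$M\in V_{e+1}$. The directions have density $\gg1/n$ in $V_{e+1}$, which gives
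the first assertion.

If $\xi$ is major, then $Z_\xi$ contains a nonzero $x_1$ with $\deg x_1<\rho$
and an $x_2$ with $\deg x_2\geq m-\rho$. Put $u=(x_1,x_2)$ and $y_i=x_i/u$.
Then $\deg y_1<\rho$ and $m-2\rho<\deg y_2<m$. Every $v\in V_{N-4\rho}$ can be
written as $y_1^2v_1+y_2^2v_2$ with
\[
 \deg v_1<2\deg y_2,\qquad
 \deg v_2<\max\{N-4\rho-2\deg y_2,\ 2\deg y_1\}.
\]
Both $v_1$ and $v_2$ lie in $V_{e+1}$. Hence $\xi$ is trivial on
$u^2v=x_1^2v_1+x_2^2v_2$. There are fewer than $q^\rho$ choices of $u$, and
each subspace $u^2V_{N-4\rho}$ has index $q^{4\rho}$ in $V_N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Fix $d$ coprime to $a$ and a point $b_0\in\mathcal B(a,d)$. For $g\in V_N$, put
\[
 \phi_M(g)\eqdef S\bigl(L_{a,M}(b_0+dg)\bigr)-1,
 \qquad
 \widehat\phi_M(\xi)\eqdef\E_g\,\phi_M(g)\xi(g).
\]
By Parseval's identity,
\[
 \E_b\,|\sigma_{a,d}(b)-1|^2=\sum_\xi\bigl|\E_M\,\widehat\phi_M(\xi)\bigr|^2.
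\]

The function $\phi_M$ is invariant under $H_M$, so $\widehat\phi_M(\xi)=0$
unless $\xi$ is trivial on $H_M$. By the Cauchy--Schwarz inequality in $M$ and
Lemma~\ref{lem:arcs}, the minor characters contribute
\[
 \ll nq^{-\rho}\,\E_M\sum_\xi|\widehat\phi_M(\xi)|^2
 \ll nq^{-\rho}\|S\|_\infty^2=q^{-\rho+o(n)}.
\]

Now let $\xi$ be major, and take $u$ from Lemma~\ref{lem:arcs}. The additive
map $v\mapsto\partial(Mv)$ sends $V_{N-4\rho}$ into $V_{N-m-2\rho}$. Its kernel
is $\{Mx^2:x\in V_{m-2\rho}\}$, because $M$ is prime. Comparing cardinalities
shows that the map is onto. Since $\partial(Mu^2v)=u\,\partial(Mv)$,
equation~\eqref{eq:core} has the following consequence. As $g$ runs over a
coset of $u^2V_{N-4\rho}$, the core $L_{a,M}(b_0+dg)$ runs uniformly over a
$u$-cell in the class $c(M,d)$.

The character $\xi$ is constant on each such coset. Hence
$|\widehat\phi_M(\xi)|\leq q^{-3\rho}$ unless $M$ is bad for $d$. The major
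characters therefore contribute at most
\[
 q^{5\rho}\bigl(q^{-3\rho}+\|S\|_\infty\,p_d\bigr)^2
 \leq2q^{-\rho}+q^{5\rho+o(n)}p_d.
\]
Multiply by $|\mathcal B(a,d)|=q^N$, sum over $d$, and apply
Lemma~\ref{lem:bad} together with $5\rho\leq k$.
\end{proof}

\section{From the covering to the bilinear bound}
\label{sec:return}

We now insert the covering weight, fix a direction, and apply
Proposition~\ref{prop:line} to the off-diagonal terms.

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
For admissible $a$, there are at most $q^{t+N}$ pairs $(d,b)$ with
$b\in\mathcal B(a,d)$. Proposition~\ref{prop:cover} and the Cauchy--Schwarz
inequality give
\[
 \sum_{a\text{ admissible}}\ \sum_{d\in\M_t}\ \sum_{b\in\mathcal B(a,d)}
 |\sigma_{a,d}(b)-1|\leq q^{n-\rho/2+o(n)}.
\]
We may thus multiply each term of the bilinear sum by $\sigma_{a,d}(b)$, at a
cost of $\|W\|_Aq^{n-\rho/2+o(n)}$. The new sum is $\E_M\Sigma_M$, where
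\[
 \Sigma_M\eqdef\sum_{d,b}\gamma_d\beta_b
 \sum_{a:\ d\mid ab+h}\alpha_a\,W(ab)\,\mu\bigl(F_a(b)\bigr)\,
 S\bigl(L_{a,M}(b)\bigr).
\]

Fix $M$ and apply the Cauchy--Schwarz inequality in $(d,b)$. This gives
\begin{equation}
\label{eq:dispersion}
 |\Sigma_M|^2\leq q^{t+n-s}\sum_{\substack{d\in\M_t\\(d,h)=1}}\
 \sum_{a,\tilde a\text{ admissible}}|I(d,a,\tilde a)|,
\end{equation}
where $I(d,a,\tilde a)$ is the sum, over
$b\in\mathcal B(a,d)\cap\mathcal B(\tilde a,d)$, of
\[
 W(ab)\overline{W(\tilde ab)}\;\mu\bigl(F_a(b)\bigr)\mu\bigl(F_{\tilde a}(b)\bigr)\;
 S\bigl(L_{a,M}(b)\bigr)S\bigl(L_{\tilde a,M}(b)\bigr).
\]
The range of $b$ is empty unless $a\equiv\tilde a\pmod d$. When it is not
empty, it is a coset of $dV_N$.

The terms with $a=\tilde a$ contribute at most
\[
 q^{t+n-s}\cdot q^{t+s+N}\,\|W\|_\infty^2\|S\|_\infty^2
 \leq q^{2n-(s-t)}n^{2r}\|W\|_\infty^2
\]
to~\eqref{eq:dispersion}.

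For $a\ne\tilde a$, expand both copies of $W$ in additive characters and
partition the range of $b$ into $M$-lines. Both values of $S$ are constant on
each line. The map $x\mapsto dMx^2$ is additive, so every character restricts
on a line to a constant times a character of $x\in V_m$.
Proposition~\ref{prop:line} therefore gives
\[
 I(d,a,\tilde a)\ll q^{N-\delta_1n}n^{2r}\|W\|_A^2.
\]
There are at most $q^t\cdot q^{2s-t}$ triples with $a\equiv\tilde a\pmod d$.
Their contribution to~\eqref{eq:dispersion} is
$O(q^{2n-\delta_1n}n^{2r}\|W\|_A^2)$.

Taking square roots and averaging over $M$ proves the theorem with $C=10^4$
and any $\delta<\min\{\delta_1/2,\,10^{-5}\}$. This also completes the proof of
Theorem~\ref{thm:main}.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

Over a small field, short sums to an arbitrary modulus remain out of reach. The
proof avoids them by choosing the modulus. Each polynomial lies on many lines,
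and the flat covering lets us keep only those whose core is smooth.
Characteristic two enters through the identity $X'=(\partial X)^2$. It makes
the cores of a progression fill a whole residue class, where smooth polynomials
can be counted by the Riemann hypothesis. In odd characteristic, derivatives
lie in a subspace of large codimension, and this step does not carry over.

The error term in Theorem~\ref{thm:main} is weaker than the power saving
obtained in~\cite{SS} for large odd $q$. The loss comes from the terms with
$i$ close to $j$, which Lemma~\ref{lem:diagonal} bounds without using any
cancellation. A power saving would require cancellation in that range. The
method also does not reach prime triples. The constants in the proof are
effective, but we have not tried to optimize them.

\appendix

\section{The local sign calculation}
\label{app:sign}

We prove Proposition~\ref{prop:sign}. If a prime divides both $X$ and $D$, then
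its square divides every $X+D^2G^2$, and we take $\varepsilon=0$. Assume from
now on that $(X,D)=1$.

Let $U$ be the affine space of all $g\in\overline{\F}_q[T^2]$ with
$\deg g\leq2\deg\Pi$, and put $Y=X+D^2g$. Then $Y$ is monic of degree $2K+1$,
and $Y'=(D\Pi)^2$. At a root of $D$, the polynomial $Y$ agrees with $X$ and does
not vanish. Hence $Y$ is inseparable exactly on the hyperplanes
\[
 \mathcal H_\alpha\eqdef\{g\in U:Y(\alpha)=0\},\qquad\Pi(\alpha)=0.
\]
These are distinct, since $1,T^2\in U$. The rational function $\Berl Y$ on $U$
is regular away from them.

\subsection{The polar part at a double root}

Fix a root $\alpha$ of $\Pi$, and abbreviate $Y_j=Y^{[j]}(\alpha)$. Thus
$Y_1=0$, and $Y_3$ is a nonzero constant by~\eqref{eq:hasse}. Let $\mathcal O$
be the completed local ring of $U$ at the generic point of $\mathcal H_\alpha$.
It has uniformizer $Y_0$. The element $Y_2$ is a unit, because adding a
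multiple of $(T+\alpha)^2$ to $g$ changes $Y_2$ and preserves $Y_0$. Modulo
$Y_0$, the polynomial $Y$ therefore has a double root at $\alpha$, and all its
other roots are simple.

By Hensel's lemma,
\[
 Y(\alpha+x)=(x^2+\beta x+\gamma)(c_0+c_1x+c_2x^2+\cdots),
\]
with $\beta,\gamma\in Y_0\mathcal O$ and all $c_i\in\mathcal O$. Comparing
coefficients gives
\[
 \gamma c_0=Y_0,\qquad\beta c_0=\gamma c_1,\qquad
 c_0\equiv Y_2,\quad c_1\equiv Y_3\pmod{Y_0}.
\]
Modulo $\mathcal O$, it follows that
\[
 \frac1\beta=\frac{c_0^2}{c_1Y_0}\equiv\frac{Y_2^2}{Y_3Y_0},
 \qquad
 \frac\gamma{\beta^2}=\frac{c_0^3}{c_1^2Y_0}\equiv\frac{Y_2^3}{Y_3^2Y_0}.
\]
The two roots near $\alpha$ contribute
\[
 \frac{\alpha^2+\alpha\beta+\gamma}{\beta^2}
 =\wp\Bigl(\frac\alpha\beta\Bigr)+\frac\gamma{\beta^2}
\]
to $\Berl Y$. All other differences of roots are units, so the remaining terms
are integral. The map $\wp$ is additive and preserves $\mathcal O$.
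Consequently,
\begin{equation}
\label{eq:psi-poly}
 \Psi(g)\eqdef\Berl Y+\sum_{\Pi(\alpha)=0}\left[
 \frac{Y^{[2]}(\alpha)^3}{Y^{[3]}(\alpha)^2\,Y(\alpha)}
 +\wp\Bigl(\frac{\alpha\,Y^{[2]}(\alpha)^2}{Y^{[3]}(\alpha)\,Y(\alpha)}\Bigr)\right]
\end{equation}
has no pole along any prime divisor of $U$. It is thus a polynomial on $U$. By
Galois invariance, it is defined over $\F_q$.

\subsection{The degree of the regular part}

We claim that $\deg\Psi\leq4$. Choose $g_1\in U$ of degree exactly $2\deg\Pi$
and coprime to $\Pi$, at which the top homogeneous part of $\Psi$ does not
vanish. Put $g=vg_1$ for an indeterminate $v$. In this subsection, $|\cdot|$
denotes the absolute value on an algebraic closure of
$\overline{\F}_q((1/v))$, so that $|v|>1$. It suffices to prove that
$|\Psi(vg_1)|\leq|v|^4$.

For a root $\alpha$ of $\Pi$, we have $|Y(\alpha)|=|v|$ and
$|Y^{[2]}(\alpha)|\leq|v|$. Each bracket in~\eqref{eq:psi-poly} is therefore at
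most $|v|^2$ in absolute value. Each term of $\Berl Y$ equals
$\wp(\theta/(\theta+\theta'))$ for two distinct roots $\theta,\theta'$ of $Y$.
It remains to show that
\begin{equation}
\label{eq:root-gap}
 |\theta|/|\theta+\theta'|\leq|v|^2.
\end{equation}
Expanding the equation $Y(\theta')=0$ about $\theta$ gives
\begin{equation}
\label{eq:newton}
 \frac1{|\theta+\theta'|}\leq\max_{j\geq2}
 \Bigl|\frac{Y^{[j]}(\theta)}{Y'(\theta)}\Bigr|^{1/(j-1)}.
\end{equation}
We also have $X(\theta)=vD(\theta)^2g_1(\theta)$.

If $|\theta|>1$, the last equation forces $|\theta|=|v|$. Then
$|Y^{[j]}(\theta)|\leq|\theta|^{2K+1-j}$ and $|Y'(\theta)|=|\theta|^{2K}$. By
\eqref{eq:newton}, $|\theta+\theta'|\geq|\theta|$.

If $|\theta|\leq1$, then $|Y^{[j]}(\theta)|\leq|v|$, and the reduction of
$\theta$ is a root of $Dg_1$. It is therefore not a root of $\Pi$, so
$|Y'(\theta)|=|D(\theta)|^2$. If the reduction is not a root of $D$, this
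quantity equals one. If it is a root of $D$, then $|X(\theta)|=1$, whence
$|D(\theta)|^2\geq1/|v|$. In both cases \eqref{eq:newton} gives
$1/|\theta+\theta'|\leq|v|^2$. This proves~\eqref{eq:root-gap} and the claim.

\subsection{Return to the M\"obius function}

For $G\in\F_q[T]$ with $\deg G\leq\deg\Pi$, define
\[
 \varepsilon(G)\eqdef-\psi\bigl(\Psi(G^2)\bigr).
\]
The map $G\mapsto G^2$ is additive and $\deg\Psi\leq4$, so every fivefold
difference of $\varepsilon$ equals one.

Let $Y=X+D^2G^2$. If $Y$ vanishes at a root of $\Pi$, then both sides of the
sign formula are zero. Otherwise $Y$ is squarefree of odd degree, and
\eqref{eq:berlekamp} gives $\mu(Y)=-\psi(\Berl Y)$. Substitute
\eqref{eq:psi-poly}. The terms involving $\wp$ add up to $\wp$ of an element of
$\F_q$, on which $\psi$ is trivial. Grouping the other terms into Galois orbits
gives $\prod_{P\mid\Pi}\kappa_P(Y)$. This proves
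Proposition~\ref{prop:sign}.\qed

\end{document}
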